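# Segal's axioms for Φ⁴₃ on Riemannian three-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct the Φ⁴₃ measure and partition function on every closed Riemannian 3-manifold as limits of lattice models, for every coupling and mass. We prove that the measure is Markov across every smooth separating surface, and that the theory satisfies Segal's gluing axioms for Riemannian bordisms of arbitrary geometry. All results are non-perturbative.

## 1. Introduction

Segal's axioms ask that a quantum field theory assign an amplitude to each manifold with boundary, and that gluing manifolds correspond to integrating over the boundary field. Kandel, Mnev and Wernli [KMW] proved this for two-dimensional scalar theories, as formal power series. They singled out the compatibility of gluing with renormalization in higher dimensions as a big open problem.

The best previous results that we know are the following.

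- In dimension two, the axioms hold non-perturbatively for $P(\varphi)_2$ [Pi, Li] and for Liouville theory [GKRV].
- In dimension three, Ivanov [Iv] glues the quartic model order by order in perturbation theory, for metrics that are products near the boundary.
- Barashkov and Gunaratnam [BG] prove gluing and the Markov property for Φ⁴₃ non-perturbatively, on flat cylinders and tori cut along a flat $\mathbb T^2$. Their boundary law is singular with respect to the Gaussian one.
- Bailleul, Dang, Ferdinand and Tô [BDFT] construct a Φ⁴₃ measure on closed 3-manifolds by stochastic quantization. They list as open its approximation by Gibbs measures, reflection positivity, the Markov property and Segal's axioms.

We construct Φ⁴₃ on all closed 3-manifolds with these four properties.

### The model

Fix $\lambda>0$ and $m^2\in\mathbb R$. Let $M$ be a closed Riemannian 3-manifold, possibly disconnected. Let $d$ be its distance truncated at 1, let $\Delta\ge0$ be its Laplacian, and put $G=(\Delta+1)^{-1}$. Then
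$$G(x,y)=\frac1{4\pi d(x,y)}+\tau(x)+O(d(x,y)).$$
Here $\tau$ is the analogue of the point-splitting tadpole of [KMW].

For a divergent integral, "f.p." means: restrict to configurations of diameter $>r$, drop multiples of $1/r$ and $\log r$, and let $r\to0$. Put
$$\beta(x)=\mathrm{f.p.}\!\int G(x,y)^3dy,\qquad q_M=m^2-1+3\lambda\tau-6\lambda^2\beta,$$
$$e(M)=\int\Big(\tfrac{3\lambda}4\tau^2+\tfrac{m^2-1}2\tau\Big)-\tfrac{3\lambda^2}4\,\mathrm{f.p.}\!\iint G(x,y)^4+\tfrac{9\lambda^3}2\,\mathrm{f.p.}\!\iiint G(x,y)^2G(y,z)^2G(z,x)^2 .$$

An *ε-net* $\Lambda$ is a maximal ε-separated subset of $M$. We identify $\mathbb R^\Lambda$ with the functions in $L^2(M)$ that are constant on the Voronoi cells $V_x$. As in [CFL], put
$$\mathcal E(u)=\langle u,Lu\rangle=\sum_{\{x,y\}}\frac{\operatorname{area}(V_x\cap V_y)}{d(x,y)}\,(u(x)-u(y))^2 .$$
Kernels are taken relative to Riemannian volume. Let $C_s=(L+s)^{-1}$, $C=C_1$ and $b(x)=\int C(x,y)^3dy$.

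An *admissible approximation* is a family of ε-nets with bare masses
$$m_\varepsilon(x)=1+q_\varepsilon(x)-3\lambda C(x,x)+6\lambda^2b(x),$$
where $q_\varepsilon$ is uniformly bounded and tends to $q_M$ in $L^1$. Define the probability measure $\mu^\varepsilon$ and the number $Z^\varepsilon$ by
$$Z^\varepsilon\mu^\varepsilon(d\varphi)=\exp\Big(-\tfrac12\mathcal E(\varphi)-\int\big(\tfrac12m_\varepsilon\varphi^2+\tfrac\lambda4\varphi^4\big)\Big)\prod_{x\in\Lambda}\Big(\frac{|V_x|}{2\pi}\Big)^{1/2}d\varphi(x).$$
The lattice vacuum energies are
$$e_1=\int\Big(\tfrac{3\lambda}4C(x,x)^2+\tfrac{m_\varepsilon-1}2C(x,x)\Big),\qquad e_2=-\tfrac{3\lambda^2}4\iint C(x,y)^4,$$
$$e_3=\tfrac{9\lambda^3}2\iiint C(x,y)^2C(y,z)^2C(z,x)^2 .$$

### Results

**Theorem A.** *For every admissible approximation, $\mu^\varepsilon$ converges weakly on $H^{-2}(M)$ to a non-Gaussian measure $\mu_M$, and*
$$Z(M)=\lim_{\varepsilon\to0}Z^\varepsilon\Big(\frac{\det(L+1)}{\det_\zeta(\Delta+1)}\Big)^{1/2}e^{e_1+e_2+e_3-e(M)}\tag{1.1}$$
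*exists in $(0,\infty)$. Both limits are independent of the approximation. Hence they are isometry invariant and multiplicative under disjoint union.*

For a closed two-sided surface $Y\subset M$ with normal coordinates $(y,n)$, put $P_r\varphi(y)=\int\varphi(y,rn)k(n)\,dn$, where $k\in C_c^\infty(\mathbb R)$ is a probability density.

**Theorem B.**

1. *If $M$ and $M'$ contain a common Riemannian open set $O$, the laws of $\varphi|_{O'}$ under $\mu_M$ and $\mu_{M'}$ are equivalent for every open $O'\Subset O$.*
2. *As $r\to0$, $P_r\varphi$ converges in probability in $H^{-2}(Y)$ to a trace $\eta$ that does not depend on $k$.*
3. *If $Y$ cuts $M$ into two parts $W$ and $E$, the restrictions of $\varphi$ to their interiors are conditionally independent given $\eta$.*
4. *If an isometric involution fixes $Y$ pointwise and exchanges $W$ and $E$, then $\mu_M$ is reflection positive.*

A *collared surface* is a closed connected orientable surface $Y$ with a germ of a metric $dn^2+g_n$ on $Y\times\mathbb R$ at $n=0$. It is *symmetric* if $g_n=g_{-n}$. A *piece* is a compact Riemannian 3-manifold in which a neighbourhood of each boundary component is identified with one side of a collared surface. Opposite sides can be glued.

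**Theorem C (Segal's axioms).** *There are finite measures $\nu_Y$ on $H^{-2}(Y)$, one for each collared surface, and measurable functions $\mathcal A_W>0$ of the boundary fields, one for each piece, with the following properties. For disconnected $Y$, $\nu_Y$ denotes the product measure.*

1. *If $M$ is closed, then $\mathcal A_M=Z(M)$.*
2. *If $W_1$ and $W_2$ are glued along any union $Y$ of boundary components, possibly empty, then almost everywhere*
$$\mathcal A_{W_1\cup_YW_2}(\eta_1,\eta_2)=\int\mathcal A_{W_1}(\eta_1,\eta)\,\mathcal A_{W_2}(\eta,\eta_2)\,\nu_Y(d\eta).$$
3. *If $M=W\cup_YE$ is closed, the trace has law $Z(M)^{-1}\mathcal A_W\mathcal A_E\,\nu_Y$. The conditional law of the field inside $W$ given the trace does not depend on $E$.*
4. *If the collars of $W$ are symmetric, then $\mathcal A_W\in L^2(\nu_{\partial W})$. On bordisms with symmetric collars, $Y\mapsto L^2(\nu_Y)$ and $W\mapsto\mathcal A_W$ define a symmetric monoidal functor to Hilbert spaces and Hilbert–Schmidt operators. It sends mirror images to adjoints.*

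As in [KMW], the categories have no identity morphisms. A non-separating cut is covered by (2), by cutting along two parallel surfaces.

**Scope.** The gluing formula holds for all collars. Hilbert spaces are claimed only for symmetric collars, as in the framework of Kontsevich and Segal [KS]. We do not treat corners. On a flat torus the cubic lattice is admissible, so $\mu_M$ is the usual Φ⁴₃ measure. On curved manifolds we expect, but do not prove, that $\mu_M$ is the measure of [BDFT].

**Method.** Gluing is exact on the lattice, but conditional independence need not survive a weak limit. Three steps overcome this.

- Correlation inequalities show that large fields are rare, so third-order perturbation theory controls the continuum limit (§4).
- Observing the field with noise adds a mass, which screens the boundary. This bounds the relative entropy between two boundary conditions, uniformly in ε (§5).
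- That bound forces conditional expectations to become functions of the continuum trace (§6).

We borrow several ideas. The continuity argument in §3 is from [BFS2]. The use of [DSS] along a flow of masses is from [BD], and the filtering view of that flow is as in [EM]. Section 4 draws on small-field expansions [Be], the Girsanov construction [BGu] and approximate flow equations [GM]. Site-dependent lattice counterterms on manifolds were studied numerically in [Br].

Throughout, ε is small. Constants $K$ and those in $\lesssim$ do not depend on ε or the net. They may depend on $M$, $\lambda$, a bound for $q=q_\varepsilon$, and fixed subsets of $M$. Inequalities between kernels are pointwise.

## 2. Linear estimates

Put $g(x,y)=1/(d(x,y)+\varepsilon)$ and $|u|_\theta=\|(L+1)^{\theta/2}u\|_2$. A *domain* $\Omega$ is the interior of a compact smooth 3-dimensional submanifold, and $\delta(x)=\operatorname{dist}(x,\partial\Omega)+\varepsilon$, with the distance truncated at 1. The *free field* is the centred Gaussian field with covariance $C$. We extend $C_s$ by zero to the orthogonal complement of $\mathbb R^\Lambda$ in $L^2(M)$.

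**Lemma 1.**

(a) $\|u\|_6\lesssim|u|_1$. If $u$ vanishes at the net points outside $\Omega$, then $\|u/\delta\|_2\lesssim|u|_1$.

(b) With $\bar t=\min(\max(t,\varepsilon^2),1)$, we have $0\le e^{-tL}(x,y)\lesssim\bar t^{-3/2}e^{-d(x,y)/\sqrt{\bar t}}$. Hence, for $s\ge1$,
$$C\lesssim g,\qquad 0\le C-C_s\lesssim\sqrt s,\qquad\|C_s^a(x,\cdot)\|_r\lesssim s^{-a+\frac32(1-\frac1r)},$$
the last whenever the exponent is negative.

(c) For $0<\theta\le1$,
$$\Big\|\int_{d(x,y)\le r}g(x,y)^3|u(x)-u(y)|\,dy\Big\|_{L^2(dx)}\lesssim_\theta(r+\varepsilon)^\theta|u|_\theta .$$

(d) $C_s\to(\Delta+s)^{-1}$ in Hilbert–Schmidt norm.

*Proof.* Cells have volume comparable to $\varepsilon^3$ and faces have area $\lesssim\varepsilon^2$. So the jump kernel of $L$ is $\lesssim\varepsilon^{-5}1_{d\le2\varepsilon}$.

The total variation of $u$ is $\sum\operatorname{area}(V_x\cap V_y)|u(x)-u(y)|$. The $L^1$ Poincaré inequality on balls of radius $O(\varepsilon)$ therefore gives, for each fixed $R$,
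$$\varepsilon\sum_{d(x,y)\le R\varepsilon}|u(x)-u(y)|^2\lesssim\mathcal E(u).$$
A partition of unity at scale ε now gives a Lipschitz interpolation $\tilde u$, equal to $u(x)$ on $B(x,\varepsilon/4)$, with
$$\|d\tilde u\|_2+\varepsilon^{-1}\|\tilde u-u\|_2\lesssim\mathcal E(u)^{1/2}.$$
The Sobolev, Hardy and Rellich theorems transfer from $\tilde u$ to $u$. This proves (a).

The Sobolev inequality implies the Nash inequality. For $\varepsilon^2\le t\le1$, the heat kernel bound is then [CKS, Theorem 3.25] with weight $t^{-1/2}d(x,\cdot)$. It extends to $t\ge1$ by contractivity, and to $t\le\varepsilon^2$ because jump rates are $\lesssim\varepsilon^{-2}$. Integrating in $t$ gives the rest of (b).

For $r\ge\varepsilon$, the interpolation gives
$$r^{-3}\iint_{d\le r}|u(x)-u(y)|^2\lesssim\min(\|u\|_2^2,\,r^2|u|_1^2).$$
By interpolation of norms, the left side is $\lesssim r^{2\theta}|u|_\theta^2$. Summing over dyadic shells gives (c).

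The normal at $z\in V_x\cap V_y$ is proportional to $\exp_z^{-1}y-\exp_z^{-1}x$. Hence the normal derivative of a smooth $f$ at $z$ is $(f(y)-f(x))/d(x,y)+O(\varepsilon)$. The divergence theorem on each cell gives
$$\langle\Delta f,u\rangle=\mathcal E(f|_\Lambda,u)+O(\varepsilon)|u|_1 .$$
So $C_s\to(\Delta+s)^{-1}$ strongly, and in norm by Rellich compactness. Since $\operatorname{Tr}C^{7/4}\lesssim1$ by (b), (d) follows. ∎

If $\mathcal Ku(x)=\int k(x,y)(u(x)-u(y))\,dy$ with $k$ symmetric, then
$$\langle\chi^2u,\mathcal Ku\rangle=\langle\chi u,\mathcal K(\chi u)\rangle-\tfrac12\iint k(x,y)(\chi(x)-\chi(y))^2u(x)u(y).\tag{2.1}$$

**Lemma 2.** Suppose $M$ and $M'$ contain a common open set $O$ on which their nets agree. Let $A\subset O$ be compact, and let primes refer to $M'$.

The free fields can be coupled so that $\sup_A\mathbb E|X-X'|^2\lesssim1$. The kernel $D=C'-C$ is uniformly bounded near $A\times A$, and for small $r$,
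$$\int_A\int_{d(x,y)\le r}g(x,y)^3|D(x,x)-D(x,y)|\,dy\,dx\lesssim r+\varepsilon.\tag{2.2}$$
Moreover $D(x,x)\to\tau'-\tau$ and $b'-b\to\beta'-\beta$, boundedly and in $L^1(A)$.

*Proof.* Take a domain with $A\subset\Omega\Subset O$. Write $X=X^\Omega+h$ and $X'=X^\Omega+h'$, with the same Dirichlet field $X^\Omega$ and with $(L+1)h=(L+1)h'=0$ in $\Omega$. By the maximum principle and $C\lesssim g$, the covariances of $h$ and $h'$ are bounded on compact subsets of $\Omega$. Their difference is $D$.

For a fixed cutoff $\chi$ in $\Omega$, (2.1) gives $\mathbb E|\chi h|_1^2\lesssim1$. Applying Lemma 1(c) to $\mathbb E[h(x)(h(x)-h(y))]$, and likewise for $h'$, gives (2.2).

By (2.2), $D(x,x)$ is within $O(r)$ in $L^1(A)$ of the average of $D(x,\cdot)$ over $B(x,r)$. That average converges by Lemma 1(d). In $b'-b$, the region $d\le r$ contributes $O(r)$ and the rest converges. Let $r\to0$. ∎

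Call two admissible approximations *matched* on an open set if their nets and bare masses agree there. Matched approximations exist on any $O'\Subset O$. Choose the net first on a compact neighbourhood of $\overline{O'}$ and extend it to each manifold. Then copy $m_\varepsilon|_{O'}$ from $M$ to $M'$, which is admissible by Lemma 2.

## 3. Correlation inequalities

For $w:\Lambda\to[0,\infty]$, let $S_w$ be the two-point function with bare mass $m_\varepsilon+w$. Spins with $w=\infty$ are set to zero. Write $S=S_0$.

The following facts hold for all finite ferromagnetic $\varphi^4$ models with site-dependent masses. Rescaling $\varphi(x)$ by $|V_x|^{1/4}$ makes our quartic coupling uniform.

- **Griffiths.** $0\le S_{w'}\le S_w$ if $w\le w'$.
- **FKG.** Increasing functions are positively correlated.
- **Newman [Ne].** $\mathbb E\varphi(f)^{2n}\le(2n-1)!!\,\langle f,S_wf\rangle^n$ for $f\ge0$.
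- **Ding–Song–Sun** [DSS, Corollary 1.3 and Remark 1.5]. In an arbitrary external field, of any signs,
$$0\le\operatorname{Cov}(\varphi(x),\varphi(y))\le S_w(x,y).\tag{3.1}$$
- **Skeleton inequalities [BFS1].** The fourth cumulant $u_4$ satisfies
$$0\le u_4+6\lambda\int\prod_{i=1}^4S_w(x_i,z)\,dz\le18\lambda^2\sum_{3\text{ pairings}}\iint S_w(x_1,z)S_w(x_2,z)S_w(z,z')^2S_w(z',x_3)S_w(z',x_4).\tag{3.2}$$

Integration by parts and (3.2) give, at the sites where $w<\infty$,
$$(L+1+w+v_w+\mathcal N_w)S_w=I-R_w,\qquad R_w\ge0,\tag{3.3}$$
where
$$\mathcal N_wu(x)=6\lambda^2\int S_w(x,y)^3(u(x)-u(y))\,dy,$$
$$v_w(x)=q(x)+3\lambda(S_w-C)(x,x)+6\lambda^2\int\big(C(x,y)^3-S_w(x,y)^3\big)dy .$$
We have $\int g(x,z)^2g(z,y)^2dz\lesssim g(x,y)$. So if $S_w\le Ng$ with $N\ge1$, then (3.2) and Lemma 1(c) give
$$R_w\lesssim N^6g^{1/2},\qquad\|\mathcal N_wu\|_2\lesssim N^3|u|_{1/4}.\tag{3.4}$$

**Lemma 3.** There is a constant $T\ge1$ such that $S_{T-1}\le C+K$.

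*Proof.* Let $w=T-1$ and $N=1+\sup|S_w-C_T|$. By (3.3),
$$C_T-S_w=C_T(v_wS_w+\mathcal N_wS_w+R_w).$$
Comparing $S_w$ with $C_T$, and $C_T$ with $C$, gives $|v_w|\lesssim\sqrt T+N^3$. Lemma 1(b) gives $C_TS_w\lesssim T^{-1/2}+N/T$ and $|C_T(x,\cdot)|_{1/4}\lesssim T^{-1/8}$. Move $\mathcal N_w$ onto $C_T(x,\cdot)$ and use (3.4). The result is
$$N\le K_0(1+T^{-1/8}N^6),$$
with $K_0\ge1$ independent of $T$.

The same bound holds with $(\lambda,q)$ replaced by $(\theta\lambda,\theta q)$ for $0\le\theta\le1$. The quantity $N$ is continuous in $\theta$ and equals 1 at $\theta=0$. For large $T$ it cannot equal $2K_0$. Hence $N<2K_0$. ∎

**Lemma 4.** For constant $w\in[0,T-1]$, $S_w\le C+K(1+\|S_w\|_{L^2\to L^2})$.

*Proof.* Put $a=T-1-w$ and $S'=S_{T-1}$. Observe $y=a\varphi+\sqrt a\,\omega$, where $\omega$ is independent white noise. Given $y$, the field has bare mass $m_\varepsilon+T-1$ and external field $y$.

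Let $F_x(\varphi)$ be the average over $\omega$ of $\mathbb E[\varphi(x)\mid y]$. By (3.1), $a\,\varphi(S'(x,\cdot))-F_x(\varphi)$ is increasing in $\varphi$. So (3.1) and FKG give
$$S_w(x,z)=\mathbb E\operatorname{Cov}(\varphi(x),\varphi(z)\mid y)+\operatorname{Cov}(F_x,\varphi(z))\le(S'+aS'S_w)(x,z).$$
Inserting the transpose of this inequality gives $S_w\le S'+aS'^2+a^2S'S_wS'$. Finally, $\|S'(x,\cdot)\|_2\lesssim1$. ∎

## 4. The continuum limit

### The flow

With Wick ordering relative to $C$, put
$$V=V_1+V_2,\qquad V_1=\int\big(\tfrac\lambda4:\!\varphi^4\!:+\tfrac q2:\!\varphi^2\!:\big),\qquad V_2=3\lambda^2\int b:\!\varphi^2\!:.$$
Let $\mathcal Z$ be the free expectation of $e^{-V}$. Then $Z^\varepsilon=\det(L+1)^{-1/2}e^{-e_1}\mathcal Z$.

Let $\mathsf B$ be a standard Brownian motion in $\mathbb R^\Lambda\subset L^2$, independent of $\varphi$. Set
$$X_s=C_s\big((s-1)\varphi+\mathsf B_{s-1}\big),\qquad s\ge1,$$
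so that $X_\infty=\varphi$. Let $\mathbb P$ and $\mathbb P_0$ be the laws of $X$ when $\varphi$ has law $\mu^\varepsilon$ and when it is the free field. Then $d\mathbb P=\mathcal Z^{-1}e^{-V(X_\infty)}d\mathbb P_0$. Under $\mathbb P_0$, $X$ is a Gaussian martingale with covariance $H_s=C-C_s$. Thus $dX_s=C_s\,d\mathsf W_s$ for a Brownian motion $\mathsf W$.

Let $\zeta$ be Gaussian with covariance $C_s$. Let $\bar U_s^k(\psi)$ be the coefficient of $z^k$ in the formal series
$$-\log\mathbb E\exp\big(-(zV_1+z^2V_2)(\psi+\zeta)\big).$$
Put $U_s^k=\bar U_s^k-\bar U_s^k(0)$, and let $\bar U_s$ and $U_s$ be the sums over $k\le3$. Write $\nabla$ for the $L^2$ gradient in $\psi$. Then $\bar U_\infty=V$. Since $\partial_sC_s=-C_s^2$,
$$\partial_s\bar U_s+\tfrac12\operatorname{Tr}(C_s^2\nabla^2U_s)=\tfrac12\|C_s\nabla U_s\|_2^2+\mathrm{Err}_s,\tag{4.1}$$
$$\mathrm{Err}_s=-\tfrac12\sum_{j,k\le3,\ j+k\ge4}\langle C_s\nabla U_s^j,C_s\nabla U_s^k\rangle .$$

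Write $s^{a+}$ for $s^{a+1/100}$.

**Lemma 5.** There are an even $p$ and $\kappa>0$ such that, whenever $\|\psi\|_p\le s^{1/4+\kappa}$,
$$\|C_s\nabla U_s^k\|_2\lesssim s^{\frac14-\frac k2+},\qquad\|C_s^2\nabla U_s^1\|_\infty\lesssim s^{-\frac54+},\qquad|\mathrm{Err}_s|\lesssim s^{-5/4},\tag{4.2}$$
$$\tfrac\lambda8\int\psi^4-Ks\le U_s(\psi)\le K\Big(s+\int\psi^4+|\psi|_{1/4}^2\Big).\tag{4.3}$$

*Proof.* Put $a_0=\frac\lambda4\psi^4+\frac12(q-3\lambda H_s(x,x))\psi^2$ and $a_j=\partial_\psi^ja_0$. Then
$$\|a_j\|_{p/(4-j)}\lesssim s^{(4-j)(1/4+\kappa)} .$$
Define
$$\Sigma_su(x)=b(x)u(x)-\int C_s(x,y)^3u(y)\,dy .$$
This is a jump operator with kernel $C_s(x,y)^3$, plus multiplication by a function with values in $[0,K\log 2s]$. So $\Sigma_s$ is positive semidefinite, and Lemma 1(c) gives
$$\|\Sigma_su\|_2\lesssim_\theta\|(L+s)^\theta u\|_2\qquad(\theta>0).\tag{4.4}$$

Wick's theorem gives
$$\bar U_s^1=\int\big(a_0+\tfrac{3\lambda}4H_s(x,x)^2-\tfrac q2H_s(x,x)\big),$$
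$$\bar U_s^2=3\lambda^2\langle\psi,\Sigma_s\psi\rangle+\mathrm{Reg}_2-3\lambda^2\int b\,H_s(x,x)-\tfrac{3\lambda^2}4\iint C_s(x,y)^4,$$
$$\bar U_s^3=-6\lambda^2\langle\psi,\Sigma_sC_sa_1\rangle-3\lambda^2\int a_2\,(C_s\Sigma_sC_s)(x,x)+\mathrm{Reg}_3+\tfrac{9\lambda^3}2\iiint C_s(x,y)^2C_s(y,z)^2C_s(z,x)^2 .$$
Here $\mathrm{Reg}_k$ is a finite linear combination of connected graphs with $k$ vertices and $n\le5$ lines $C_s$. At most two lines join any pair of vertices, and a vertex of degree $j$ carries $a_j$. The graphs with a triple line have combined with $V_2$ into the terms containing $\Sigma_s$.

In a graph of $\mathrm{Reg}_k$, fix one vertex and integrate the product of the lines over the others. The result is
$$\lesssim s^{n/2-3(k-1)/2}.\tag{4.5}$$
For a chain this is Lemma 1(b). For a triangle with multiplicities $n_i\le2$, use Young's inequality with $\sum1/r_i=2$ and $n_i/3<1/r_i\le1$. Such exponents exist because $n\le5$.

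The graph has $4k-2n$ external legs. By (4.5) and Hölder's inequality, its value is $O(s^{3/2-k/2+})$ and its gradient has $L^2$ norm $O(s^{5/4-k/2+})$.

For the remaining terms, (4.4) and Lemma 1(b) give
$$\|C_s\Sigma_s\|_{2\to2}=\|\Sigma_sC_s\|_{2\to2}\lesssim s^{\theta-1},\qquad(C_s\Sigma_sC_s)(x,x)\lesssim s^{\theta-1/2},$$
$$\|C_s(a_2f)\|_2\lesssim s^{-1/2+2\kappa+3/p}\|f\|_2,\qquad\|C_s^2a_1\|_\infty\lesssim s^{-2+9/(2p)}\|a_1\|_{p/3}.$$
The gradients of these terms are combinations of $\Sigma_s\psi$, $\Sigma_sC_sa_1$, $a_2C_s\Sigma_s\psi$ and $a_3(C_s\Sigma_sC_s)(x,x)$. So (4.2) holds once $\theta$, $\kappa$ and $1/p$ are small enough.

The same estimates give $U_s=\int a_0+3\lambda^2\langle\psi,\Sigma_s\psi\rangle+O(s)$, which implies (4.3). ∎

### Comparison with perturbation theory

Fix a large $t$. Let $\chi_t\in[0,1]$ be a continuous function of $\|X_t\|_p$, equal to 1 below $\frac14t^{1/4+\kappa}$ and to 0 above $\frac12t^{1/4+\kappa}$. Put
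$$\sigma=\inf\{s\ge t:\|X_s\|_p\ge s^{1/4+\kappa}\}.$$
Let $\mathbb Q$ agree with $\mathbb P_0$ up to time $t$, and afterwards be the law of
$$dX_s=C_s\,d\mathsf W'_s-1_{s<\sigma}\,C_s^2\nabla U_s(X_s)\,ds,\tag{4.6}$$
where $\mathsf W'$ is a Brownian motion. Put
$$z_t=\mathbb E_0[\chi_te^{-U_t(X_t)}],\qquad\hat{\mathbb Q}=z_t^{-1}\chi_te^{-U_t(X_t)}\mathbb Q .$$

Under $\mathbb P_0$ we have $\mathbb E_0\chi_t\to1$, $\mathbb E_0\int X_t^4\lesssim t$ and $\mathbb E_0|X_t|_{1/4}^2\le t\operatorname{Tr}C^{7/4}\lesssim t$. So (4.3) and Jensen's inequality give $z_t\ge e^{-Kt}$ and
$$z_t^{-1}\chi_te^{-U_t(X_t)}\le\exp\Big(Kt-\tfrac\lambda8\int X_t^4\Big).\tag{4.7}$$

**Proposition 6.** Fix $K_1$ and assume $S\le C+K_1t^{1/2+\kappa}$. Then
$$\|\mathbb P-\hat{\mathbb Q}\|_{TV}=o(1),\qquad\mathcal Ze^{\bar U_t(0)}=(1+o(1))z_t,$$
where $o(1)\to0$ as $t\to\infty$, uniformly in ε and in bounded $q$.

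*Proof.* For $t\le s_0\le s\le2s_0$ we have $C_s=(1-(s-s_0)C_s)C_{s_0}$. Hence
$$\|X_s\|_p\le4\|s_0C_{s_0}\varphi\|_p+2\|C_{s_0}\mathsf B_{s-1}\|_p .$$
By the hypothesis and Lemma 1(b), both fields on the right have pointwise variance $\lesssim s_0^{1/2+\kappa}$. Newman's and Doob's inequalities give
$$\mathbb P\Big(\sup_{s_0\le s\le2s_0}\|X_s\|_p\ge\tfrac14s_0^{1/4+\kappa}\Big)\lesssim s_0^{-p\kappa/2}.$$
Summing over $s_0=2^jt$ gives $\mathbb P(\chi_t=1,\ \sigma=\infty)=1-o(1)$.

Under $\mathbb Q$, the drift in (4.6) has sup norm $\lesssim s^{-1+}$, by (4.2) and $\|C_s\|_{2\to\infty}\lesssim s^{-1/4}$. Its integral up to time $s$ is $O(s^{1/100})$. The same dyadic argument shows that the martingale part stays below $\frac14s^{1/4+\kappa}$ in $L^p$ with probability $1-o(1)$. That part is independent of $X_t$. Hence $\hat{\mathbb Q}(\sigma=\infty)=1-o(1)$.

The drift has $L^2$ norm $\lesssim s^{-5/4+}$, so $X$ converges almost surely under both $\mathbb Q$ and $\mathbb P_0$. For fixed ε it follows that $\int_t^\infty\|C_s\nabla U_s(X_s)\|_2^2ds<\infty$ almost surely under both. The two measures are therefore equivalent, with the Girsanov density [LS, Chapter 7].

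Itô's formula and (4.1) now give, on $\{\sigma=\infty\}$,
$$\mathcal Z\,d\mathbb P=\exp\Big(-\bar U_t(X_t)-\int_t^\infty\mathrm{Err}_s(X_s)\,ds\Big)d\mathbb Q .$$
The integral is $O(t^{-1/4})$ on this event. Multiply by $\chi_t$ and compare total masses. ∎

**Proposition 7.** $S\le C+K$.

*Proof.* By Lemma 4 it suffices to bound the operator norm $\|S\|$. Take $t$ large, independently of ε, and suppose $\|S\|\ge t^{1/2+\kappa}$. By Lemma 3 and continuity, some constant $w\in[0,T-1]$ has $\|S_w\|=t^{1/2+\kappa}$. By Lemma 4, Proposition 6 applies with $q$ replaced by $q+w$.

Let $f\ge0$ be a normalized top eigenfunction of $S_w$. Under $\hat{\mathbb Q}$, (4.7) gives $\int X_t^4\lesssim t$ with probability $1-o(1)$. By (4.6), $(X_\infty-X_t)(f)$ is small in probability. Hence $|\varphi(f)|\lesssim t^{1/4}$ with $\mathbb P$-probability $1-o(1)$.

On the other hand, Newman's inequality and the Paley–Zygmund inequality give
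$$\mathbb P\big(\varphi(f)^2\ge\tfrac12t^{1/2+\kappa}\big)\ge\tfrac1{12}.$$
This is a contradiction for large $t$. ∎

### Convergence in Theorem A

Fix $t$. Realize $X_t=\int_1^tC_s\,d\mathsf W_s$ for all ε with one cylindrical Brownian motion on $L^2(M)$. By Lemma 1(d) and Gaussian moment bounds, $X_t$ converges in every $L^r$, $r<\infty$, jointly in space and probability. The functions $H_t(x,x)$ and $q_\varepsilon$ converge in every such $L^r(M)$. The kernels $C$ and $C_t$ converge in measure and are $\lesssim1/d$.

Dominated convergence and (4.5) show that the graphs in $\mathrm{Reg}_k$ converge in probability. In the terms with $\Sigma_t$, discard the jumps of length at most $r$. By Lemma 1(c) this costs $O((r+\varepsilon)^{1/4})$ in probability, because $X_t$, $C_ta_1$ and $C_t(x,\cdot)$ have $|\cdot|_{1/4}$ norms bounded in mean. What remains converges. Thus $U_t(X_t)$ converges in probability.

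Next, $\bar U_t(0)-e_2-e_3$ converges. Substituting $C_t=C-H_t$, the only term not covered by the preceding argument or by dominated convergence is
$$-3\lambda^2\iint C(x,y)^3\big(H_t(x,x)-H_t(x,y)\big)=-3\lambda^2\,\mathbb E_0\langle X_t,\Sigma_1X_t\rangle .$$
It converges by the same truncation. None of these limits depends on the approximation.

Let $F$ be bounded and Lipschitz on $H^{-2}(M)$. Propositions 6 and 7 and (4.6) give
$$\mu^\varepsilon(F)=z_t^{-1}\mathbb E_0[F(X_t)\chi_te^{-U_t(X_t)}]+o(1),$$
$$\log\mathcal Z+e_2+e_3=\log z_t-(\bar U_t(0)-e_2-e_3)+o(1),$$
with $o(1)\to0$ as $t\to\infty$, uniformly in ε. For fixed $t$ the main terms converge as $\varepsilon\to0$, by bounded convergence. So the left sides converge, to limits independent of the approximation.

The measures $\mu^\varepsilon$ are tight because $\|S\|\lesssim1$. This proves Theorem A except for non-Gaussianity, which is shown after Lemma 9.

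**Corollary 8.** For each $\gamma>0$, $\varphi\sim\mu^\varepsilon$ can be coupled with a field $\tilde X$ so that
$$\mathbb P(\|\varphi-\tilde X\|_\infty>\gamma)\le\gamma,$$
and so that $\tilde X$ has relative entropy at most $K_\gamma$ with respect to the free field.

*Proof.* Under $\hat{\mathbb Q}$, put $\tilde X=X_\infty+\int_t^\sigma C_s^2\nabla U_s^1(X_s)\,ds$. By (4.2), $\|\tilde X-X_\infty\|_\infty\lesssim t^{-1/4+}$. The remaining drift has energy
$$\int_t^\sigma\|C_s\nabla(U_s^2+U_s^3)\|_2^2\,ds\lesssim1 .$$
So (4.7) and Girsanov's theorem bound the entropy by $Kt$. Take $t$ large and apply Proposition 6. ∎

## 5. The influence of boundary conditions

Fix a domain $\Omega$.

**Lemma 9.** Let $B\subset\Omega$ and $s\ge0$. Let $w=s1_B$ in $\Omega$ and $w=\infty$ outside. For $h\ge0$, the function $u=S_wh$ satisfies
$$(L+\mathcal N_w+s1_B)u\le h+K\big(\sqrt{1+s}+\delta^{-1}\big)u\quad\text{in }\Omega,\tag{5.1}$$
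with $K$ independent of $B$ and $s$. Also $S\ge C-K$.

*Proof.* Let $C^w=(L+1+w)^{-1}$ and $\ell=\sqrt{1+s}+\delta^{-1}$. Compare $C^w$ with the Dirichlet resolvent of $L+1+s$ in $\Omega$. The maximum principle and Lemma 1(b) give
$$0\le(C-C^w)(x,y)\lesssim\ell(x)\qquad(x\in\Omega).$$

Put $N=\sup(C^w-S_w)_+$. Since $S_w\le S\le C+K$, we get in $\Omega$
$$-K(\ell+N)\le v_w\le K+K\int g^2\min(g,\ell+N)\lesssim\log(2+\ell+N).$$
By (3.3), $C^w-S_w=C^w(v_wS_w+\mathcal N_wS_w+R_w)$.

The first term on the right is at most $K\|(v_w)_+\|_4$, since $\|g(x,\cdot)\|_{8/3}\lesssim1$. The other two are bounded, by (3.4) and
$$|C^w(x,\cdot)|_{1/4}^2\le(C^w)^{7/4}(x,x)\le C^{7/4}(x,x)\lesssim1 .$$
The first inequality here uses operator monotonicity and concavity of the fourth root. The second uses domination of heat kernels.

Therefore $N\lesssim\|\log(2+\ell)\|_4+\log(2+N)$, and so $N\lesssim\log(2+s)$. This gives $v_w\ge-K\ell$. Now (5.1) follows from (3.3) and $R_w\ge0$. The case $\Omega=M$, $s=0$ gives $S\ge C-K$. ∎

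*Non-Gaussianity.* Let $f$ be the uniform probability density on a ball of small radius $r$. For small ε, $Sf\gtrsim1/r$ on that ball. By (3.2), the fourth cumulant of $\varphi(f)$ is at most $-c/r+K\log(1/r)<0$. Moments converge by Newman's inequality. This completes the proof of Theorem A.

Let $S^\Omega$ be $S_w$ for $s=0$. Define the boundary flux
$$\rho=-1_{\Omega^c}LS^\Omega1\ge0,\qquad\rho(v)=\int\rho\,v .$$
It is supported within $O(\varepsilon)$ of $\partial\Omega$.

**Lemma 10.** For each $\gamma>0$ and all sufficiently small ε,
$$\rho(|v|)\le\gamma|v|_1+K_\gamma\|v\|_2\qquad(v\in\mathbb R^\Lambda).\tag{5.2}$$
In particular $\rho(1)\lesssim1$.

*Proof.* Let $u=S^\Omega1$, so that $0\le u\lesssim1$. Testing (5.1) against $u$ gives $\mathcal E(u)\lesssim1+\|u/\delta\|_2$. Hardy's inequality then gives $|u|_1+\|u/\delta\|_2\lesssim1$. By (5.1) and (3.4), $Lu\le f$ in $\Omega$ for some $f\ge0$ with $\|f\|_2\lesssim1$.

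Let $\chi_r$ be a $1/r$-Lipschitz cutoff, equal to 1 for $\delta\le r$ and to 0 for $\delta\ge2r$. Test (5.1) against $\chi_r^2u$ and use (2.1). The cutoff term from $\mathcal N_w$ is $O(r\log(1/r))$. For $\varepsilon\ll r$ we obtain
$$\mathcal E(\chi_ru)\lesssim r^{1/2}+\int_{r/2\le\delta\le3r}\frac{u^2}{\delta^2}.$$
By the pigeonhole principle, some $r\in\{2^{-J},\dots,2^{-2J}\}$ has $\mathcal E(\chi_ru)\lesssim1/J$.

For $v\ge0$,
$$\rho(v)=\int_\Omega(Lu)\chi_{r/4}v-\mathcal E(\chi_ru,\chi_{r/4}v)\lesssim\|v\|_2+J^{-1/2}\big(|v|_1+r^{-1}\|v\|_2\big).$$
Take $J$ large, and use $\mathcal E(|v|)\le\mathcal E(v)$. ∎

**Lemma 11 (screening).** In Lemma 9, suppose that $B$ lies in a fixed compact subset of $\Omega$ and that $h=0$ on $B$. If $\operatorname{dist}(B',B^c)\ge r$ with $0<r\le1$, then
$$\|u\|_{L^2(B')}\lesssim r^{-5}(1+s)^{-1}\|u\|_1 .$$

*Proof.* Let $\zeta\in[0,1]$ be $1/r$-Lipschitz, equal to 1 on $B'$ and to 0 off $B$. Put
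$$v=\zeta^5u,\qquad\bar s=1+s,\qquad Q^2=\mathcal E(v)+\bar s\|v\|_2^2 .$$
Test (5.1) against $\zeta^{10}u$. Since $s-K\sqrt{\bar s}\ge\bar s/2-K'$, $Q^2$ is bounded by a constant times the sum of $\|v\|_2^2$ and the two cutoff terms in (2.1).

By symmetry, consider only pairs with $\zeta(x)\ge\zeta(y)$. For these,
$$(\zeta(x)^5-\zeta(y)^5)^2\lesssim r^{-2}d(x,y)^2\zeta(x)^8 .$$
The cutoff term of $\mathcal N_w$ is therefore $\lesssim r^{-2}\iint g(x,y)v(x)u(y)\lesssim r^{-2}\|v\|_2\|u\|_1$. For the cutoff term of $L$, use that neighbouring sites satisfy
$$\zeta(x)^8\lesssim\zeta(x)^4\zeta(y)^4+(\varepsilon/r)^3\zeta(x)^5 .$$
Altogether,
$$Q^2\lesssim r^{-2}\int\zeta^8u^2+r^{-5}\|v\|_2\|u\|_1 .$$

Hölder's and Sobolev's inequalities give
$$\int\zeta^8u^2=\int v^{8/5}u^{2/5}\le\|u\|_1^{2/5}\|v\|_2\|v\|_6^{3/5}\lesssim\bar s^{-1/2}Q^{8/5}\|u\|_1^{2/5}.$$
Hence $Q\lesssim r^{-5}\bar s^{-1/2}\|u\|_1$. The claim follows from $\|v\|_2\le\bar s^{-1/2}Q$. ∎

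Let $\mu^{\Omega,\xi}$ be the lattice measure in $\Omega$ conditioned on the spins $\xi$ outside $\Omega$. Write $\operatorname{Ent}$ for relative entropy.

**Proposition 12.** For compact $A\subset\Omega$ and all $\xi,\xi'$,
$$\operatorname{Ent}\big(\mu^{\Omega,\xi}|_A\ \big|\ \mu^{\Omega,\xi'}|_A\big)\lesssim\rho(|\xi-\xi'|)^2 .$$

*Proof.* Let $B_n=\{x:\operatorname{dist}(x,A)<r_0/(n+1)\}$, with $B_0\Subset\Omega$. Define $w_s$ by $w_0=0$ and $\dot w_s=1_{B_{n+1}}$ during stage $n$, that is, for $2^n\le1+s<2^{n+1}$. During that stage, $w_s\ge(2^n-1)1_{B_n}$.

Observe the field through
$$dy_s=\dot w_s(\varphi\,ds+d\mathsf B_s).$$
Given the observations up to time $s$, the field has extra mass $w_s$ and extra external field $y_s$. Let $\alpha_s(y)$ and $\alpha'_s(y)$ be its conditional means for the two boundary conditions.

On $A$ we have $y_s/s\to\varphi$. By data processing and lower semicontinuity, the entropy in question is at most that between the two observation processes. By the innovations theorem and Girsanov's theorem [LS, Chapter 7], the latter equals
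$$\tfrac12\,\mathbb E\int_0^\infty\|\dot w_s(\alpha_s-\alpha'_s)\|_2^2\,ds .$$

A boundary condition acts as an external field. The two fields differ pointwise by at most $h=-1_\Omega L(1_{\Omega^c}|\xi-\xi'|)$, and $h$ vanishes on $B_0$. Integrate (3.1) along the segment between them and apply Griffiths' inequality. During stage $n$, for every $y$,
$$|\alpha_s-\alpha'_s|\le u_n,$$
where $u_n$ is the function $u$ of Lemma 9 with $B=B_n$ and extra mass $2^n-1$.

Moreover $\|u_n\|_1\le\|S^\Omega h\|_1=\rho(|\xi-\xi'|)$. By Lemma 11 with $r\gtrsim(n+1)^{-2}$, the entropy is
$$\lesssim\sum_{n\ge0}2^n(n+1)^{20}4^{-n}\,\rho(|\xi-\xi'|)^2 .\qquad∎$$

## 6. Proof of Theorem B

We use the entropy inequality
$$\mu(\mathcal B)\le\frac{\operatorname{Ent}(\mu|\mu')+\log2}{\log(1/\mu'(\mathcal B))}.\tag{6.1}$$

### Local equivalence

**Proposition 13.** Let approximations on $M$ and $M'$ be matched on $O$, and let $A\subset O$ be compact. For each $\gamma>0$ there is $\gamma'>0$ such that, for small ε and every event $\mathcal B$ depending on the spins in $A$,
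$$\mu'^\varepsilon(\mathcal B)\le\gamma'\quad\Longrightarrow\quad\mu^\varepsilon(\mathcal B)\le\gamma .$$

*Proof.* Choose a domain with $A\subset\Omega\Subset O$. The two models have the same $\mu^{\Omega,\xi}$ and the same $\rho$. Couple the fields along the chain
$$\varphi,\quad\tilde X,\quad X,\quad X',\quad\tilde X',\quad\varphi' .$$
The outer links come from Corollary 8. The middle link joins the free fields as in Lemma 2. The other two come from Talagrand's Gaussian transport inequality [Ta], which gives $\mathbb E|\tilde X-X|_1^2\le2\operatorname{Ent}(\tilde X|X)$.

By (5.2), we can arrange $\rho(|\varphi-\varphi'|)\le K_\gamma$ with probability at least $1-\gamma/3$. On this event, Proposition 12 bounds the relative entropy of the conditional laws on $A$.

If $\mu'^\varepsilon(\mathcal B)\le\gamma'$, then $\mu^{\Omega,\varphi'}(\mathcal B)\le\sqrt{\gamma'}$ with probability at least $1-\sqrt{\gamma'}$. Apply (6.1), average, and take $\gamma'$ small. ∎

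By symmetry, the portmanteau theorem and inner regularity, this proves B(1).

### The trace

For the continuum free field and $f\in C^\infty(Y)$, $P_rX(f)$ converges in $L^2$ to a limit independent of $k$. Also $\|P_r\psi\|_\infty\le\|\psi\|_\infty$. Apply Corollary 8 and (6.1) to the difference of two smearings, and let $\varepsilon\to0$. This shows that $P_r\varphi(f)$ converges in probability under $\mu_M$, to a limit independent of $k$.

Since $0\le S\lesssim g$, we have $\mathbb E\,P_r\varphi(f)^2\lesssim\|f\|_{L^2(Y)}^2$ uniformly in $r$. The convergence therefore holds in $H^{-2}(Y)$, proving B(2). Taking $k$ supported on one side shows that $\eta$ is measurable with respect to the field on either open side of $Y$.

### Only the trace survives

Let $Y=\partial\Omega$, and fix a sequence $\varepsilon\to0$. Call functions $\Phi_\varepsilon$ of the lattice field *trace-determined* if there are bounded continuous $\Psi_n$ on $H^{-2}(Y)$ with
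$$\lim_{n\to\infty}\limsup_{r\to0}\limsup_{\varepsilon\to0}\mu^\varepsilon\big(|\Phi_\varepsilon-\Psi_n(P_r\varphi)|\wedge1\big)=0.\tag{6.2}$$
In that case $\Psi_n(\eta)$ is Cauchy in probability, with a limit $\Phi(\eta)$. The pair $(\varphi,\Phi_\varepsilon)$ then converges in law to $(\varphi,\Phi(\eta))$.

**Lemma 14.** Suppose $|\Phi_\varepsilon|\lesssim1$ and $|\Phi_\varepsilon(\xi)-\Phi_\varepsilon(\xi')|\lesssim\rho(|\xi-\xi'|)$. Then a subsequence of $\Phi_\varepsilon$ is trace-determined.

*Proof.* **Step 1: compactness for the free field.** Let $\omega$ be white noise on $M$. Put $X=G^{1/2}\omega$ and $F_\varepsilon=\Phi_\varepsilon(C^{1/2}\omega)$. Let $\Pi$ be a finite-rank spectral projection of $\Delta$. The Gaussian Poincaré inequality and (5.2) give
$$\|F_\varepsilon-\mathbb E[F_\varepsilon\mid\Pi\omega]\|_{L^2}\lesssim\gamma+K_\gamma\|C^{1/2}(1-\Pi)\| .$$
Since $C^{1/2}$ converges in norm to the compact operator $G^{1/2}$, the right side can be made uniformly small.

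The conditional expectations are uniformly bounded and uniformly Lipschitz functions of finitely many variables. By Arzelà–Ascoli, a subsequence of $F_\varepsilon$ converges in $L^2$ to some $\Phi^0(X)$.

**Step 2: the limit depends only on the trace.** For $h\in C^\infty(M)$, put $h_\varepsilon=C^{1/2}G^{-1/2}h$. Then $h_\varepsilon-h|_\Lambda$ is bounded in $|\cdot|_1$ and tends to zero in $L^2$. By (5.2), $\limsup\rho(|h_\varepsilon|)\lesssim\sup_Y|h|$. The Cameron–Martin theorem gives
$$|\Phi^0(X+h)-\Phi^0(X)|\lesssim\sup_Y|h|\quad\text{almost surely}.\tag{6.3}$$
Smooth functions vanishing on $Y$ are dense in $\{h\in H^1(M):h|_Y=0\}$. Invariance under these shifts implies that $\Phi^0$ is a function of the Gaussian trace $X|_Y$.

**Step 3: smoothing.** The covariance of $X|_Y$ is $\mathsf N^{-1}$, where $\mathsf N$ is the sum of the Dirichlet-to-Neumann maps of $\Delta+1$ on the two sides. This is a positive elliptic operator of order one. Its quadratic form $\min\{\|h\|_{H^1}^2:h|_Y=f\}$ is a Dirichlet form. So for $a>0$, $e^{-a\mathsf N}$ is smoothing and contracts the sup norm.

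Let $\zeta_a$ be Gaussian with covariance $(1-e^{-2a\mathsf N})\mathsf N^{-1}$, and put
$$\Psi_a(\eta)=\mathbb E\,\Phi^0(e^{-a\mathsf N}\eta+\zeta_a).$$
This is defined for every $\eta\in H^{-2}(Y)$, because smooth shifts of $\zeta_a$ have laws equivalent to that of $X|_Y$.

By (6.3), $\Psi_a$ is continuous on $H^{-2}(Y)$, and it is Lipschitz for the sup norm uniformly in $a$. Also $\Psi_a(X|_Y)\to\Phi^0$ in $L^2$ as $a\to0$, by strong continuity of the Ornstein–Uhlenbeck semigroup. Thus (6.2) holds for the free field, with $a=1/n$.

**Step 4: transfer.** By (6.1), (6.2) also holds for the field $\tilde X$ of Corollary 8. The function $\Phi_\varepsilon-\Psi_a\circ P_r$ is Lipschitz for the sup norm, uniformly in $\varepsilon$, $a$ and $r$. Replacing $\tilde X$ by $\varphi$ therefore costs $O(\gamma)$. Let $\gamma\to0$. ∎

### Markov property and reflection positivity

Let $\Omega$ be the interior of $W$. Let $F$ and $F'$ be bounded continuous functions of finitely many $\varphi(f)$, with the $f$ compactly supported in the interiors of $W$ and $E$ respectively.

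By Proposition 12 and Pinsker's inequality, $\Phi_\varepsilon(\xi)=\mu^{\Omega,\xi}(F)$ satisfies the hypotheses of Lemma 14. The identity $\mu^\varepsilon(FF')=\mu^\varepsilon(\Phi_\varepsilon F')$ therefore passes to the limit along a subsequence:
$$\mu_M(FF')=\mu_M(\Phi(\eta)F').$$
Since $\eta$ is measurable from the interior of $E$, this proves B(3).

A reflection $\vartheta$ as in B(4) preserves both $\mu_M$ and $\eta$. Hence
$$\mu_M\big(F\cdot(F\circ\vartheta)\big)=\mu_M\big(\mathbb E[F\mid\eta]^2\big)\ge0.\qquad∎$$

## 7. Proof of Theorem C

Let $W,W'$ be pieces with the same boundary collars and sides. Let $E,E'$ be pieces with the opposite sides. Choose nets on the four pieces that agree on a common two-sided collar.

Choose admissible bare masses on $W\cup E$ and $W'\cup E'$ that agree on this collar. By Lemma 2, their restrictions to the pieces are also admissible on $W'\cup E$ and $W\cup E'$.

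**Lemma 15.** Put $M=(W\cup E)\sqcup(W'\cup E')$ and $M'=(W'\cup E)\sqcup(W\cup E')$. Then
$$Z^\varepsilon(M')/Z^\varepsilon(M)\to Z(M')/Z(M).$$

*Proof.* Both manifolds consist of the same four pieces, and each piece has a neighbourhood common to both. We must show that the normalizing factors in (1.1) have ratio tending to 1.

*Determinants.* The two lattices have equally many sites, so
$$\log\frac{\det(L'+1)}{\det(L+1)}=\int_0^\infty e^{-t}\big(\operatorname{Tr}e^{-tL}-\operatorname{Tr}e^{-tL'}\big)\frac{dt}t .$$
At distances bounded below, Lemma 1(b) gives $e^{-tL}(x,y)\lesssim t$. For $t\le\varepsilon^2$ this follows by integrating the heat equation. By the maximum principle, the difference of traces is $O(t)$, uniformly in ε.

For each $t$ the traces converge, by Lemma 1(b,d). The integral therefore converges to its continuum analogue, which is the logarithm of the ratio of zeta determinants.

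*Vacuum energies.* Let $D=C'-C$ near the diagonal. Since the bare masses agree,
$$e'_1-e_1=\int\Big(\tfrac{3\lambda}4D(x,x)^2+\big(\tfrac12q_\varepsilon+3\lambda^2b\big)D(x,x)\Big).$$
Fix a small $r$ and split $b$ at distance $r$. By Lemmas 1(d) and 2, up to errors $o(1)+O(r)$,
$$e'_1-e_1=\int\Big(\tfrac{3\lambda}4(\tau'^2-\tau^2)+\Big(\tfrac{m^2-1}2+\tfrac{3\lambda^2}{16\pi^2}\log\tfrac1r\Big)(\tau'-\tau)\Big)+3\lambda^2\iint_{d\le r}C(x,y)^3D(x,x),$$
$$e'_2-e_2=-\tfrac{3\lambda^2}4\Big(\iint_{d>r}G'(x,y)^4-\iint_{d>r}G(x,y)^4\Big)-3\lambda^2\iint_{d\le r}C(x,y)^3D(x,y).$$
The last terms cancel up to $O(r)$, by (2.2). The logarithms cancel because
$$\iint_{d>r}G(x,y)^4=\frac{\operatorname{Vol}M}{(4\pi)^3r}+\frac{\log(1/r)}{4\pi^2}\int\tau+\mathrm{f.p.}\!\iint G(x,y)^4+O(r).$$

In $e'_3-e_3$, configurations of diameter at most $r$ contribute $O(r)$, because $D$ is bounded. The others converge by dominated convergence. Their logarithmic divergence is proportional to the volume, which is the same for $M$ and $M'$.

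Letting $\varepsilon\to0$ and then $r\to0$ gives $\sum_i(e'_i-e_i)\to e(M')-e(M)$. ∎

**Proposition 16.** There is a measurable function $r_{W,W'}>0$ of the trace such that, for every $E$ and every measurable $F\ge0$ depending on the field in the interior of $E$,
$$Z(W\cup E)\,\mu_{W\cup E}(F)=Z(W'\cup E)\,\mu_{W'\cup E}\big(F\,r_{W,W'}(\eta)\big).\tag{7.1}$$

*Proof.* Let $\varrho^E_\varepsilon$ be the density of the law of the spins in $E$ under $\mu^\varepsilon_{W\cup E}$, relative to their law under $\mu^\varepsilon_{W'\cup E}$. Let $\varrho^+_\varepsilon$ be the same density for $E$ enlarged by a thin, fixed part of the common collar. Both are uniformly integrable, by Proposition 13.

The density $\varrho^+_\varepsilon$ depends only on spins next to the boundary of the enlarged set. These lie in a fixed compact subset of the interior $\Omega$ of $W'$. Furthermore,
$$\varrho^E_\varepsilon(\xi)=\mu^{\Omega,\xi}(\varrho^+_\varepsilon).$$

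For each $n$, Proposition 12 and Pinsker's inequality show that $\mu^{\Omega,\xi}(\varrho^+_\varepsilon\wedge n)$ satisfies the hypotheses of Lemma 14. By uniform integrability and a diagonal argument, $\varrho^E_\varepsilon$ is trace-determined along a subsequence. Call its limit $\varrho^E(\eta)$. Then
$$\mu_{W\cup E}(F)=\mu_{W'\cup E}(F\varrho^E(\eta)),$$
first for bounded continuous cylinder functions and then for all $F\ge0$. This identity determines $\varrho^E$ almost everywhere. It is positive by B(1).

It remains to remove the dependence on $E$. On the lattice,
$$\frac{Z^\varepsilon(W\cup E)}{Z^\varepsilon(W'\cup E)}\,\varrho^E_\varepsilon$$
is the ratio of the integrals over the spins of $W$ and of $W'$, with the adjacent exterior spins fixed. It is thus the same function of the collar spins for $E$ and for $E'$.

By Proposition 13 on the collar, (6.2) for $\varrho^E_\varepsilon$ also holds under $\mu^\varepsilon_{W'\cup E'}$, with the same $\Psi_n$. Lemma 15 now gives
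$$\frac{Z(W\cup E)}{Z(W'\cup E)}\,\varrho^E=\frac{Z(W\cup E')}{Z(W'\cup E')}\,\varrho^{E'}\quad\text{almost everywhere}.$$
This common function is $r_{W,W'}$. ∎

**The measures and amplitudes.** For each collared surface $Y$, choose pieces $D_Y^-$ and $D_Y^+$ whose boundaries are the two sides of $Y$. Handlebodies with suitable metrics will do. If $Y$ is symmetric, choose them to be mirror images. Put $N_Y=D_Y^-\cup D_Y^+$ and
$$\nu_Y=Z(N_Y)\cdot(\text{law of the trace on }Y\text{ under }\mu_{N_Y}).$$
For a piece $W$, let $W^\circ$ be the disjoint union of the caps with the same boundary sides as $W$. Define
$$\mathcal A_W=r_{W,W^\circ}.$$
If $W$ is closed, then $W^\circ$ is empty and $\mathcal A_W=Z(W)$. This is C(1).

**Gluing.** Let $W=W_1\cup_YW_2$, with remaining boundaries $Y_1$ and $Y_2$. Let $E$ be the union of the caps that close $W$.

In $W\cup E$, use (7.1) to replace $W_1$ by $W_1^\circ$, and then $W_2$ by $W_2^\circ$. At each step, all traces are measurable from outside the replaced piece. The resulting manifold is $N_{Y_1}\sqcup N_Y\sqcup N_{Y_2}$. So for $F(\eta_1,\eta,\eta_2)\ge0$,
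$$Z(W\cup E)\,\mu_{W\cup E}(F)=\int F\,\mathcal A_{W_1}(\eta_1,\eta)\,\mathcal A_{W_2}(\eta,\eta_2)\,d\nu_{Y_1}\,d\nu_Y\,d\nu_{Y_2}.\tag{7.2}$$

If $F$ does not depend on $\eta$, we may instead replace $W$ by $W^\circ$ in one step. The left side of (7.2) then equals $\int F\mathcal A_W\,d\nu_{Y_1}d\nu_{Y_2}$. Comparing the two expressions proves C(2).

**Conditional laws.** With $Y_1$ and $Y_2$ empty, (7.2) is the formula in C(3). Apply (7.1) with the roles of interior and exterior exchanged. It shows that changing the exterior multiplies the law inside $W$ by a function of $\eta$ alone. The conditional law given $\eta$ is therefore unchanged.

**Hilbert spaces.** Suppose the collars of $W$ are symmetric, and let $\overline W$ be its mirror image. Isometry invariance and the choice of caps give $\mathcal A_{\overline W}=\mathcal A_W$. By C(1) and C(2),
$$\int\mathcal A_W^2\,d\nu_{\partial W}=Z(W\cup\overline W)<\infty .$$
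So $\mathcal A_W$ is a Hilbert–Schmidt kernel for any division of $\partial W$ into incoming and outgoing parts, and the mirror image gives the adjoint. Composition and tensor products are given by C(2). This proves C(4). ∎

## References

- [BD] R. Bauerschmidt, B. Dagallier, *Log-Sobolev inequality for the φ⁴₂ and φ⁴₃ measures*, arXiv:2202.02295.
- [BDFT] I. Bailleul, N. V. Dang, L. Ferdinand, T. D. Tô, *Φ⁴₃ measures on compact Riemannian 3-manifolds*, arXiv:2304.10185.
- [Be] G. Benfatto et al., *Ultraviolet stability in Euclidean scalar field theories*, Comm. Math. Phys. 71 (1980).
- [BFS1] D. Brydges, J. Fröhlich, A. Sokal, *The random-walk representation of classical spin systems and correlation inequalities II: the skeleton inequalities*, Comm. Math. Phys. 91 (1983), 117–139.
- [BFS2] D. Brydges, J. Fröhlich, A. Sokal, *A new proof of the existence and nontriviality of the continuum φ⁴₂ and φ⁴₃ quantum field theories*, Comm. Math. Phys. 91 (1983), 141–186.
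- [BG] N. Barashkov, T. S. Gunaratnam, *The Markov property for φ⁴₃ on the cylinder*, arXiv:2506.21466.
- [BGu] N. Barashkov, M. Gubinelli, *The Φ⁴₃ measure via Girsanov's theorem*, arXiv:2004.01513.
- [Br] R. Brower et al., *Lattice φ⁴ field theory on Riemann manifolds: numerical tests for the 2-d Ising CFT on S²*, arXiv:1803.08512.
- [CFL] N. Christ, R. Friedberg, T. D. Lee, *Weights of links and plaquettes in a random lattice*, Nucl. Phys. B 210 (1982).
- [CKS] E. Carlen, S. Kusuoka, D. Stroock, *Upper bounds for symmetric Markov transition functions*, Ann. Inst. H. Poincaré Probab. Statist. 23 (1987).
- [DSS] J. Ding, J. Song, R. Sun, *A new correlation inequality for Ising models with external fields*, arXiv:2107.09243.
- [EM] A. El Alaoui, A. Montanari, *An information-theoretic view of stochastic localization*, IEEE Trans. Inform. Theory 68 (2022).
- [GKRV] C. Guillarmou, A. Kupiainen, R. Rhodes, V. Vargas, *Segal's axioms and bootstrap for Liouville theory*, arXiv:2112.14859.
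- [GM] M. Gubinelli, S.-J. Meyer, *The FBSDE approach to sine-Gordon up to 6π*, preprint (2024).
- [Iv] A. V. Ivanov, *Renormalization, cutoff, and gluing for a quartic model with boundary*, arXiv:2608.23069.
- [KMW] S. Kandel, P. Mnev, K. Wernli, *Two-dimensional perturbative scalar QFT and Atiyah–Segal gluing*, arXiv:1912.11202.
- [KS] M. Kontsevich, G. Segal, *Wick rotation and the positivity of energy in quantum field theory*, Q. J. Math. 72 (2021).
- [Li] J. Lin, *The Bayes principle and Segal axioms for P(φ)₂, with application to periodic covers*, preprint (2024).
- [LS] R. Liptser, A. Shiryaev, *Statistics of Random Processes I*, Springer.
- [Ne] C. Newman, *Inequalities for Ising models and field theories which obey the Lee–Yang theorem*, Comm. Math. Phys. 41 (1975), 1–9.
- [Pi] D. Pickrell, *P(φ)₂ quantum field theories and Segal's axioms*, Comm. Math. Phys. 280 (2008).
- [Ta] M. Talagrand, *Transportation cost for Gaussian and other product measures*, Geom. Funct. Anal. 6 (1996).
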